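\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem*{appendice}{Appendix}
\newtheorem{observation}[equation]{Observation}
\newtheorem{formulas}[equation]{Formulas}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{\large A first-order phase transition for Lennard-Jones potentials with a long attractive tail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the classical gas in $\R^3$ with the Lennard-Jones potential
$\Phi(r)=(m r^{-n}-n r^{-m})/(n-m)$ has a first-order phase transition at every sufficiently low temperature $T$, for all exponents $3<m\le4$, $m<n\le 17/4$. The density jumps from $O(T)$ to a value of order one, at a chemical potential that tends to minus the stability constant. For $3<m<4$ and arbitrary $n$, the same holds unless some nearly optimal clusters are fractal. The proof requires no knowledge of the condensed phase. The $12$--$6$ potential is not covered.
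\end{abstract}

\section{Introduction}

The Lennard-Jones, or Mie, potential with exponents $n>m>3$ is
$$\Phi(x)=\frac{m\,|x|^{-n}-n\,|x|^{-m}}{n-m},\qquad x\in\R^3 .$$
Every other difference of these two powers is obtained from it by a change of units. For a finite $Q\subset\R^3$, let $H(Q)$ be the sum of $\Phi(x-y)$ over unordered pairs. The stability constant is the least $B$ such that $H(Q)\ge-B|Q|$ for all $Q$. Yuhjtman \cite{Y} proved $B\le14.316$ for the exponents $12$ and $6$.

The interest of $B$ is that it delimits a region where the system is known to be a gas. By Procacci and Yuhjtman \cite{PY}, the Mayer series converges at inverse temperature $\beta$ for activities
\begin{equation}\label{PY}
|\lambda|<\Big(e^{\beta B+1}\int_{\R^3}\big(1-e^{-\beta|\Phi|}\big)\Big)^{-1}.
\end{equation}
One expects the gas to condense near $\lambda=e^{-\beta B}$ when $\beta$ is large. Proving this for a natural pair potential is an old problem; see \cite{LMP,HJLP}.

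We prove it for $3<m\le4$ and $m<n\le17/4$ (theorem \ref{main}). This covers every integrable attraction whose first moment is infinite, up to and including the $r^{-4}$ law that holds between a charge and a polarizable atom. For $3<m<4$ and any $n$, including $n=12$, we reduce the problem to a weak form of the crystallization conjecture (theorem \ref{general}).

Ruelle \cite{RWR} proved a phase transition for the two-component Widom--Rowlinson model, using its symmetry. Lebowitz and Penrose \cite{LP} treated the limit of infinite range. Lebowitz, Mazel and Presutti \cite{LMP} reached a finite range by adding a four-body repulsion, and He, Jauslin, Lebowitz and Peled \cite{HJLP} by tying the interaction to a grid of boxes. Dereudre and Renaud-Chan \cite{DR} treated saturated many-body interactions. Two recent preprints \cite{OAI} construct special radial pair potentials in $\R^3$ whose free energy has a kink in the temperature. The closest earlier result is Johansson's \cite{Joh}, for a gas on the line with attraction $r^{-m}$, $1<m<2$. Jansen \cite{Jan} showed, for finite range and under assumptions on the ground states, that the density grows rapidly near the chemical potential $-B$; whether it jumps was left open. We know of no earlier proof of a phase transition for a potential of the above family in $\R^3$.

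Our proof goes by contradiction. Without a jump, there would be homogeneous equilibrium states of very small density at still smaller temperature. Their energy per particle would be almost $-B$. So each particle would have a crowded neighbourhood inside an almost empty space, as in a sponge. We cut such a state along a plane and replace one half by a mirror image of the other. In equilibrium this cannot lower the free energy. The change is linear in the pair correlation, and can be computed. For $m=4$ the attractive pairs contribute nothing to it and the repulsive pairs make it negative. Apart from a local cost at the mirror, only a term proportional to the overall density can compensate. Hence the density cannot be small.

Reflections as a source of infrared bounds go back to \cite{FSS,FILS}, and were applied to a particle model in \cite{HJLP}. Our gas is not known to be reflection positive. We use the reflected configuration only as a trial state in the variational principle, and control the long-range attraction by comparison with the Neumann heat kernel.

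We fall short of the $12$--$6$ potential. The bound $17/4$ comes from a crude estimate of the local cost and is not optimal, but the condition $m\le4$ is essential to the method. We also do not show that the condensed phase is a crystal.

Section 2 collects the facts we need about the potential and its equilibrium states. Section 3 proves that the mirror cannot lower the free energy, and section 4 deduces a bound on density fluctuations. Section 5 estimates the energy of the mirror from above. The theorems are proved in section 6, and the numerical inequalities in the appendix.

\section{Elementary facts}

\begin{notation}
We put $\eps=n-m$ and $T=1/\beta$, and assume $3<m\le4$ throughout. The letters $c,C$ denote positive constants that depend only on $n,m$. We write $|X|$ for the volume or the cardinality of $X$, and $x=(\xi,h)\in\R^2\times\R$ for points. Radial functions are also regarded as functions of $r=|x|$. The Fourier transform is $\hat F(k)=\int F(x)e^{-ik\cdot x}dx$.
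\end{notation}

The function $\Phi$ decreases on $(0,1]$ to $\Phi(1)=-1$, and then increases to $0$.

\begin{observation}\label{mono}
For each $r$, the value $\Phi(r)$ is nondecreasing in $n$ and in $m$. Hence $B$ is nonincreasing in both.
\end{observation}

\begin{proof}
We have $\Phi(e^v)+1=nm\int_0^v(e^{-ms}-e^{-ns})\,ds/(n-m)$. For $v\le0$, the absolute value of the integrand increases with both exponents. For $v\ge0$, this is the distribution function of a sum of independent exponential variables with rates $m$ and $n$.
\end{proof}

\begin{formulas}\label{gauss}
Let $g_t(x)=e^{-|x|^2/t}$. Then
$$-\Phi=\int_0^\infty g_t\,w(t)\,dt,\qquad
w(t)=\frac1{\eps t}\Big(\frac{n\,t^{-m/2}}{\Gamma(m/2)}-\frac{m\,t^{-n/2}}{\Gamma(n/2)}\Big).$$
Fix $R_0\ge1$ such that $c\le t^{1+m/2}w(t)\le C$ for $t\ge R_0^2$. For $R\ge R_0$, put
$$K_R=\int_{R^2}^\infty g_t\,w(t)\,dt,\qquad \Phi_R=\Phi+K_R=-\int_0^{R^2}g_t\,w(t)\,dt .$$
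These integrals give
$$0\le K_R(r)\le C(R+r)^{-m},\qquad |\Phi_R(r)|\le Cr^{-m}e^{-r^2/2R^2}\quad(r\ge R).$$
\end{formulas}

For a bounded $A\subset\R^3$, consider the measure $\sum_N dx_1\cdots dx_N/N!$ on configurations in $A$. Let $\Xi_A$ be the integral of $e^{-\beta(H(Q)-\mu|Q|)}$ against it. The pressure $p(\mu)=\lim T\log\Xi_A/|A|$, taken along cubes, is convex and nonnegative. If a law $P$ has density $f$ with respect to this measure, put $I(P)=\int f\log f$. Jensen's inequality gives $I(P)\ge-|A|$ and
\begin{equation}\label{gibbs}
-T\log\Xi_A\le\E_P\big(H(Q)-\mu|Q|\big)+T\,I(P).
\end{equation}

Now let $P$ be the law of a stationary point process $\omega$, with density $\rho$ and mean energy $e$ per unit volume, and let $P_A$ be its restriction to $A$. By superadditivity, the limit $\mathcal I=\lim I(P_A)/|A|\ge-1$ exists, and $I(P_A)\le\mathcal I|A|$ for every box $A$.

The potential $\Phi$ is superstable, regular and non-integrably divergent at the origin. Therefore the following variational principle holds (\cite{G94}, and \cite{G95}, theorem 3.4):
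\begin{equation}\label{var}
-p(\mu)=\min_P\,(e-\mu\rho+T\mathcal I).
\end{equation}
The minimizers are the stationary tempered Gibbs measures. They have finite local second moments, and some of them are ergodic \cite{R70}. If $p$ is differentiable at $\mu$, then (\ref{var}) shows that every minimizer has density $p'(\mu)$.

We call \emph{state} the average over all rotations of an ergodic minimizer. A state is again a minimizer. Its pair measure $\nu$ is defined by
$$\E\sum_{x\in\omega\cap A}\ \sum_{y\in\omega\setminus\{x\}}F(y-x)=\rho|A|\int F\,d\nu .$$
Put $\sigma=\delta_0+\nu$ and $S_s=\int|x|^{-s}d\nu$. Then $e=\rho(mS_n-nS_m)/2\eps$. The measure $\sigma$ is rotation invariant and positive definite. Thus $\int F\,d\sigma=\int\hat F\,d\hat\sigma$ for a rotation invariant measure $\hat\sigma\ge0$, and the mean ergodic theorem gives $\hat\sigma(\{0\})=\rho$. The density seen by a particle at scale $R$ is
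$$u(R)=(2\pi R^2)^{-3/2}\int e^{-|x|^2/2R^2}d\sigma=\int e^{-R^2|k|^2/2}d\hat\sigma .$$
It decreases to $\rho$ as $R\to\infty$.

A sequence of states, with varying $T$ and $\mu$, is called \emph{dilute} if $\rho\to0$ and $T/\rho\to0$. Our goal is to show that there is no such sequence.

\begin{proposition}\label{dilute}
Along a dilute sequence, $p/\rho\to0$, $e/\rho\to-B$, and both $S_m$ and $S_n$ tend to $2B$.
\end{proposition}

\begin{proof}
Applying the definition of $B$ to dilations of $\omega\cap A$, for large cubes $A$, we get
\begin{equation}\label{dil}
(m\theta^nS_n-n\theta^mS_m)/\eps\ge-2B\qquad(\theta>0).
\end{equation}
In particular $e+B\rho\ge0$. By (\ref{var}),
\begin{equation}\label{pup}
0\le p+(e+B\rho)\le\rho(\mu+B)+T .
\end{equation}
Given $\eta>0$, choose $Q$ with $H(Q)\le-(B-\eta)|Q|$. Repeat it periodically, with the copies so far apart that they attract, and let each particle move in a small ball. This gives $\rho_\eta,C_\eta>0$ such that, for all $\mu$ and $T$,
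\begin{equation}\label{plow}
p\ge\rho_\eta(\mu+B-2\eta-C_\eta T).
\end{equation}
Along a dilute sequence, (\ref{pup}) and (\ref{plow}) imply $\limsup(\mu+B)\le0$. Dividing (\ref{pup}) by $\rho$ then gives the first two limits.

So the left side of (\ref{dil}) tends to $-2B$ at $\theta=1$. Together with (\ref{dil}) at $\theta=1/2$, this bounds $S_m$ and $S_n$. For any limit point of $(S_m,S_n)$, the left side of (\ref{dil}) has its minimum $-2B$ at $\theta=1$. Differentiating there, we find $S_n=S_m=2B$.
\end{proof}

From now on we discard the first terms of a dilute sequence, so that $\rho\le1$ and $S_n\le3B$. Then $\sigma(|x|\le2)\le C$. By the Cauchy--Schwarz inequality, any two unit cubes $D,D'$ satisfy
\begin{equation}\label{mom}
\E\,|\omega\cap D|\,|\omega\cap D'|\le C\rho,\qquad\sigma(D)\le C .
\end{equation}

\section{A mirror cannot lower the free energy}

Fix $b=0.15$. Keep the particles above a horizontal plane, and add the mirror images of those whose height exceeds $b$. Omitting the other images keeps the two halves at distance at least $b$. For a radial potential $U$, the resulting change of energy per unit area will turn out to be $\rho W[U]$, where
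$$W[U]=\frac12\int\Omega_U\,d\sigma,\qquad
\Omega_U(\xi,h)=\int_{\max(h,\,2b-h)}^\infty U(\xi,s)\,ds-|h|\,U(\xi,h).$$
The last term is taken to be $0$ at the origin. We write $W^0$ and $\Omega^0_U$ for the same expressions with $b=0$.

Given $L>0$ and $j\in\mathbb Z$, put $\tau_jz=jL+z$ for even $j$, and $\tau_jz=(j+1)L-z$ for odd $j$. These maps act on the third coordinate of $\R^3$. The first proposition says that such reflections can only increase a Gaussian attraction.

\begin{proposition}\label{neumann}
Let
$$G(h)=\frac1L\int_{z,\,z+h\in[0,L]}\ \sum_{j\in\mathbb Z}e^{-(z-\tau_j(z+h))^2/t}\,dz .$$
The functions $e^{-|\xi|^2/t}\big(G(h)-e^{-h^2/t}\big)$ and $\Omega^0_{g_t}$ have nonnegative Fourier transforms.
\end{proposition}

\begin{proof}
Let $\Delta$ be the Neumann Laplacian on $[0,L]$, and let $e_k(z)=L^{-1/2}e^{ikz}$. By the method of images,
$$\hat G(k)=\sqrt{\pi t}\,\langle e_k,e^{t\Delta/4}e_k\rangle .$$
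The unit vector $e_k$ belongs to the form domain $H^1(0,L)$. So the spectral measure of $-\Delta$ in this vector has mean $\|e_k'\|^2=k^2$. By Jensen's inequality, $\hat G(k)\ge\sqrt{\pi t}\,e^{-tk^2/4}$, which is the transform of $e^{-h^2/t}$.

As $L\to\infty$, the terms $j=0,\pm1$ give
$$L\big(G(h)-e^{-h^2/t}\big)\longrightarrow\int_{|h|}^\infty e^{-s^2/t}ds-|h|e^{-h^2/t},$$
and the other terms vanish. Thus $\Omega^0_{g_t}$ is a pointwise limit of positive definite functions.
\end{proof}

\begin{proposition}\label{wall}
Along a dilute sequence, uniformly in $R\ge R_0$,
$$W[\Phi_R]\ge-CR^{3-m}-o(1).$$
\end{proposition}

\begin{proof}
Fix one state $P$ of the sequence, $0<\delta\le b$, $L\ge4$ and an integer $J$. Put $M=JL$ and $A=[0,M]^2\times[0,L]$. For $0\le j<J$, let $A_j=A$ if $j$ is even, and $A_j=[0,M]^2\times[b,L-b]$ if $j$ is odd. The slabs $\tau_jA_j$ lie in $[0,M]^3$, at distance at least $b$ from each other.

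\underline{Step 1: the trial state.} Exact copies would have too little entropy, so we copy only a coarse description. Divide $A$ into boxes, called cells, that do not cross the planes $z=b$ and $z=L-b$. Choose the sides of a cell comparable to $\delta\sqrt{1+z_*}$, where $z_*$ is its distance to the horizontal faces of $A$. Let $\ell$ be the list of the numbers $N_D=|\omega\cap D|$ over all cells $D$.

A variable with values in $\{0,1,2,\dots\}$ and mean $a$ has entropy at most $1+\log(1+a)$. The function $(1+z)^{-3/2}\log(2+z)$ is integrable on $[0,\infty)$. Hence the Shannon entropy of $\ell$ is at most $C_\delta M^2$, where $C_\delta$ does not depend on $L$ or on the state.

Given $\ell$, let $\omega_0,\dots,\omega_{J-1}$ be independent with law $P_A(\,\cdot\,|\ell)$. Apply (\ref{gibbs}) in $[0,M]^3$ to the configuration $\bigcup_j\tau_j(\omega_j\cap A_j)$, and average over $\ell$. A conditional density is at most the unconditional one divided by $P(\ell)$. So slab $j$ contributes at most $\mathcal I|A_j|+C_\delta M^2$ to the average of $I$. Its mean internal energy is
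$$e|A_j|-\frac12\,\E\sum_{x\in\omega\cap A_j}\ \sum_{y\in\omega\setminus A_j}\Phi(x-y).$$
Using $e-\mu\rho+T\mathcal I=-p$, we obtain
\begin{equation}\label{trial}
-T\log\Xi_{[0,M]^3}\le-p\sum_j|A_j|+C_\delta TJM^2+Y[\Phi]+Z .
\end{equation}
Here
$$Y[U]=\E\sum_{i<j}\ \sum_{\substack{x\in\omega\cap A_i\\y\in\omega\cap A_j}}U(\tau_ix-\tau_jy)
-\frac12\sum_j\E\sum_{\substack{x\in\omega\cap A_j\\y\in\omega\setminus A_j}}U(x-y),$$
and $Z$ is the error made by using a single $\omega$, instead of $\omega_i$ and $\omega_j$, in the first sum.

\underline{Step 2: $|Z|\le C\delta^2\rho JM^2$.} Regard $\omega\cap A$ as a measure and put $\zeta=\omega-\E(\omega|\ell)$. By conditional independence,
$$Z=-\sum_{i<j}\E\int_{A_i}\int_{A_j}\Phi(\tau_ix-\tau_jy)\,\zeta(dy)\,\zeta(dx).$$
On a cell $D$, the measure $\zeta$ has mass $0$ and total variation at most $2N_D$. So two cells $D,D'$ contribute at most
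$$4N_DN_{D'}\operatorname{diam}D\,\operatorname{diam}D'\,\sup|\nabla^2\Phi| .$$
Let $r$ be the distance between $\tau_iD$ and $\tau_jD'$. Then $r\ge b$ and $r\ge z_*+z_*'$. The supremum is therefore at most $C(1+r)^{-m-2}$, and the product of the diameters is at most $C\delta^2(1+r)$. Moreover $1+|\tau_ix-\tau_jy|\le C(1+r)$ on $D\times D'$. By (\ref{mom}),
\begin{align*}
|Z|&\le C\delta^2\,\E\sum_{i<j}\ \sum_{x,y\in\omega\cap A}(1+|\tau_ix-\tau_jy|)^{-m-1}\\
&\le C\delta^2\rho JM^2\int_0^\infty(1+z)^{2-m}dz .
\end{align*}
The integral is finite because $m>3$.

\underline{Step 3: large slabs.} Let $Y_L[U]=\lim_{J\to\infty}Y[U]/JM^2$. For the potentials used here, this limit exists by dominated convergence, once $Y$ is written as an integral against $\sigma$. Since $\sum_j|A_j|/JM^2\to L-b$, inequality (\ref{trial}) becomes
\begin{equation}\label{trial2}
0\le bp+C_\delta T+C\delta^2\rho+Y_L[\Phi_R]-Y_L[K_R].
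\end{equation}

Let $Y^0_L$ be defined like $Y_L$, with $A_j=A$ for all $j$. Add the terms $i=j$ to the first sum in $Y$, with weight $1/2$, and the equal terms $y\in\omega\cap A$ to the second. This gives
$$Y^0_L[g_t]=\frac{\rho L}2\int e^{-|\xi|^2/t}\big(G(h)-e^{-h^2/t}\big)\,d\sigma ,$$
which is nonnegative by proposition \ref{neumann}. Hence $Y^0_L[K_R]\ge0$. The difference between $Y_L$ and $Y_L^0$ involves only pairs with a particle in an omitted layer. By (\ref{mom}) and formulas \ref{gauss}, these contribute at most $C\rho R^{3-m}$. So $Y_L[K_R]\ge-C\rho R^{3-m}$ for every $L$.

Finally let $L\to\infty$. Since $\Phi_R$ has Gaussian decay, only pairs near a common face of two slabs survive in $Y_L[\Phi_R]$, and there is one such face per slab. Consider particles $x$ and $y=x+(\xi,h)$ at heights $z>0$ and $z+h>b$ above the face; the case $y=x$ is included. The vertical distance from $x$ to the image of $y$ is $s=2z+h$. It ranges over $s>\max(h,2b-h)$, with $dz=ds/2$. The second sum in $Y$ gives $\frac\rho2\int|h|\Phi_R\,d\nu$ per face. Thus $Y_L[\Phi_R]\to\rho W[\Phi_R]$, and (\ref{trial2}) yields
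$$W[\Phi_R]\ge-CR^{3-m}-bp/\rho-C_\delta T/\rho-C\delta^2 .$$
We know that $p/\rho\to0$ and $T/\rho\to0$, and $\delta$ is arbitrary.
\end{proof}

\section{Density fluctuations at large scales}

For $m<4$, large-scale inhomogeneities make the mirror very profitable. This gives an infrared bound.

\begin{proposition}\label{IR}
Let $m<4$. All but finitely many states of a dilute sequence satisfy
$$\int_1^\infty R^{3-m}\big(u(R)-\rho\big)\,dR\le C .$$
\end{proposition}

\begin{proof}
We have
$$W[\Phi_R]=W[\Phi_{R_0}]-\int_{R_0^2}^{R^2}W[g_t]\,w(t)\,dt .$$
By (\ref{mom}) and $S_n\le3B$, the first term is at most $C$. Also
$$|W[g_t]-W^0[g_t]|\le b\int g_t\,d\sigma\le Ct^{3/2},$$
and $t^{3/2}w(t)$ is integrable at infinity. Since $W^0[g_t]\ge0$, we can let $R\to\infty$ in proposition \ref{wall} and get
\begin{equation}\label{sum}
\int_{R_0^2}^\infty W^0[g_t]\,w(t)\,dt\le C .
\end{equation}

Write $\Omega^0_{g_1}=e^{-|\xi|^2}\psi(h)$, with $\psi(h)=\int_{|h|}^\infty e^{-s^2}ds-|h|e^{-h^2}$. Then $\int\psi=0$ and $\int h^2\psi=-2/3$, so $\hat\psi>0$ in a punctured neighbourhood of $0$. Therefore the nonnegative function $\hat\Omega^0_{g_1}$ has spherical averages at least $c$ on some shell $k_0\le|k|\le2k_0$. By scaling and rotation invariance,
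$$W^0[g_t]=\frac{t^2}2\int\hat\Omega^0_{g_1}(\sqrt t\,k)\,d\hat\sigma\ \ge\ c\,t^2\,\hat\sigma\big(k_0\le\sqrt t\,|k|\le2k_0\big).$$
Inserting this in (\ref{sum}) and integrating first in $t$, we find
$$\int_{0<|k|\le k_0/R_0}|k|^{m-4}\,d\hat\sigma\le C .$$
The integral $\int_1^\infty R^{3-m}e^{-R^2|k|^2/2}dR$ is at most $C|k|^{m-4}$ for every $k\ne0$. It is at most $Ce^{-|k|^2/2}$ for $|k|>k_0/R_0$. Since $u(1)\le C$ by (\ref{mom}), the statement follows.
\end{proof}

\section{Upper bound for the energy of the mirror}

In this section $n\le17/4$. We compare the kernel of the mirror with a combination of $r^{-m}$ and $r^{-n}$, whose integrals against $\nu$ we know. Put
$$y=y(r)=\frac{1-r^{-\eps}}{\eps},\qquad\text{so that}\qquad y\le\log r,\qquad-r^m\Phi(r)=1+my .$$
A bar denotes the average over the sphere of radius $r$. On that sphere, $h$ is uniformly distributed in $[-r,r]$.

\begin{formulas}\label{cs}
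For $U=r^{-s}$ we have $\bar\Omega^0_U=c_sr^{1-s}$, where
\begin{align*}
c_s+\frac12&=\int_0^1\!\!\int_h^\infty(1-h^2+v^2)^{-s/2}dv\,dh\\
&=\int_1^\infty q^{1-s}\operatorname{artanh}(1/q)\,dq=\sum_{j\ge0}\frac1{(2j+1)(s+2j-1)} .
\end{align*}
The substitution is $q^2=1-h^2+v^2$. The series telescopes at $s=4$, so $c_4=0$, and $c_s$ has the sign of $4-s$. Put
$$d(m,n)=m\,\frac{c_m-c_n}{n-m}=\sum_{j\ge0}\frac{m}{(2j+1)(m+2j-1)(n+2j-1)} .$$
Writing $d=d(m,n)$, we obtain
\begin{equation}\label{gain}
-r^m\bar\Omega^0_\Phi=r\,(c_m+d+mc_ny)=r\,\big(c_m(1+my)+d\,r^{-\eps}\big).
\end{equation}
Part (a) of the appendix shows that $d(m,n)\ge0.49$ for $3<m\le4$ and $3<n\le17/4$.
\end{formulas}

\begin{proposition}\label{kernel}
Let $\kappa=0.065+mc_n^+$, where $c_n^+=\max(c_n,0)$. For every $r>0$,
$$\bar\Omega_\Phi(r)\le-r^{-m}\big(0.185+\kappa\,y(r)\big).$$
\end{proposition}

\begin{proof}
\underline{Claim:} $-r^m\bar\Omega^0_\Phi\ge mc_n^+y+0.49\min(r,r^{3/4})$.

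If $c_n\ge0$, this follows from the first expression in (\ref{gain}), because $(r-1)y\ge0$. If $c_n<0$ and $r\le1$, it follows from the same expression, because $y\le0$.

Suppose that $c_n<0$ and $r>1$. The second expression in (\ref{gain}) is at least $r(mc_my+0.49\,r^{-\eps})$. This suffices when $\eps\le1/4$. When $\eps>1/4$, we have
$$mc_m=(4-m)\,d(m,4)\ge0.49\,(\eps-\tfrac14).$$
Also $y$ is the average over $s\in[0,\eps]$ of the decreasing function $r^{-s}\log r$, so
$$r^{-1/4}-r^{-\eps}=\int_{1/4}^\eps r^{-s}\log r\,ds\le(\eps-\tfrac14)\,y .$$
Thus $mc_my+0.49\,r^{-\eps}\ge0.49\,r^{-1/4}$, which proves the claim.

The difference $\Omega_\Phi-\Omega^0_\Phi$ is the integral of $-\Phi(\xi,s)$ over $|h|\le s\le\max(h,2b-h)$. This interval has length $2b$ for $h\le0$, and $2(b-h)^+$ for $h\ge0$. Its average length is therefore at most $b+b^2/2r$. All the points $(\xi,s)$ have norm at least $r$.

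\underline{Region 1:} $r\ge1$. The integrand is at most $-\Phi(r)\le r^{-m}(1+4y)$. Using $(1+4\log r)/r\le4e^{-3/4}$, we get
$$r^m(\bar\Omega_\Phi-\bar\Omega^0_\Phi)\le0.1713+0.6\,y .$$
On the other hand, the tangent to the exponential at $y=0.8$ gives
$$0.49\,r^{3/4}\ge0.49\,e^{3y/4}\ge0.49\,e^{0.6}(0.4+0.75\,y)\ge0.357+0.669\,y .$$
The difference between the two bounds exceeds $0.185+0.065\,y$, as required.

\underline{Region 2:} $r\le1$. The integrand is at most $1$, so $r^m(\bar\Omega_\Phi-\bar\Omega^0_\Phi)\le0.17\,r^2$. As $y\le\log r$, it is enough to check that
$$0.49\,r-0.17\,r^2-0.065\log r\ge0.185 .$$
This is part (b) of the appendix.
\end{proof}

\begin{proposition}\label{upper}
All but finitely many states of a dilute sequence satisfy, for every $R\ge R_0$,
$$W[\Phi_R]\le-2+CR^{4-m}u(R)+CR^{3-m}.$$
\end{proposition}

\begin{proof}
For $|x|\le R$, formulas \ref{gauss} give
$$\Omega_{\Phi_R}=\Omega_\Phi+\Omega_{K_R}\le\Omega_\Phi+CR^{1-m}.$$
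For $|x|>R$ they give $\Omega_{\Phi_R}\le CR^{1-m}e^{-|x|^2/2R^2}$. These two error terms have integral at most $CR^{4-m}u(R)$ against $\sigma$.

On $0<|x|\le R$ we apply proposition \ref{kernel}, which is allowed because $\nu$ is rotation invariant. Extending its majorant to $|x|>R$ costs at most $CR^{3-m}$, by (\ref{mom}). Adding the atom of $\sigma$ at the origin, we get
\begin{align*}
W[\Phi_R]\le{}&\frac12\int_{2b}^\infty\Phi(s)\,ds-\frac{0.185}2\,S_m-\frac{\kappa}{2\eps}(S_m-S_n)\\
&+CR^{4-m}u(R)+CR^{3-m}.
\end{align*}
By proposition \ref{dilute}, the first line tends to $\frac12\int_{0.3}^\infty\Phi-0.185\,B$. By observation \ref{mono}, this number is largest for $(n,m)=(17/4,4)$. For those exponents, part (c) of the appendix bounds it by $18.3-0.185\times110<-2$.
\end{proof}

\section{The phase transition}

\begin{theorem}\label{main}
Let $3<m\le4$ and $m<n\le17/4$. There are $T_0,\rho_*,C_*>0$, with $C_*T_0<\rho_*$, such that the following holds. For every $T\le T_0$ there is a chemical potential $\mu_c(T)$ at which the one-sided derivatives of the pressure satisfy
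$$p'_-(\mu_c)\le C_*T,\qquad p'_+(\mu_c)\ge\rho_* .$$
Moreover $\mu_c(T)\to-B$ as $T\to0$.
\end{theorem}

\begin{proof}
Suppose that there is a dilute sequence. Propositions \ref{wall} and \ref{upper} give constants $c$ and $R_1\ge R_0$ such that all but finitely many of its states satisfy
$$R^{4-m}u(R)\ge c\qquad(R\ge R_1).$$
If $m=4$, let $R\to\infty$ for each state. This gives $\rho\ge c$, a contradiction. If $m<4$, integrate against $dR/R$ from $R_1$ to $R_2$. By proposition \ref{IR},
$$c\log(R_2/R_1)\le C+\rho\,R_2^{4-m}/(4-m).$$
This is false if we first fix $R_2$ large and then let $\rho\to0$.

So there is no dilute sequence. Equivalently, there is $C_*\ge1$ such that no state has density in $[C_*T,\rho_*]$, where $\rho_*=1/C_*$. In particular, $p'(\mu)$ avoids this interval wherever it exists.

By (\ref{pup}), $p'(\mu)\to0$ as $\mu\to-\infty$. By (\ref{plow}) with $\eta=1$, $p'$ exceeds $C_*T$ somewhere if $T$ is small. The derivative of a convex function is monotone and exists outside a countable set. Hence the two inequalities hold at
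$$\mu_c=\sup\{\mu:\ p'(\mu)\text{ exists and is less than }C_*T\}.$$

Letting $\mu$ decrease to $\mu_c$ in (\ref{pup}) gives $\mu_c+B\ge-T/\rho_*$. Letting $\mu$ increase to $\mu_c$ in (\ref{pup}) and (\ref{plow}) gives
$$\rho_\eta(\mu_c+B-2\eta-C_\eta T)\le C_*T\,|\mu_c+B|+T .$$
So $\limsup_{T\to0}(\mu_c+B)\le2\eta$ for every $\eta>0$.
\end{proof}

\begin{cor}
For these exponents, let $(0,\lambda_s(\beta))$ be the largest interval of activities $\lambda=e^{\beta\mu}$ on which the pressure is analytic. Then $\beta^{-1}\log\lambda_s(\beta)\to-B$ as $\beta\to\infty$.
\end{cor}

\begin{proof}
The theorem gives $\lambda_s\le e^{\beta\mu_c}$. The lower bound follows from (\ref{PY}), where the integral is at most $C(1+\beta)$.
\end{proof}

The restriction on $n$ was used only in section 5. Without it we have a conditional result. Let
$$\mathcal N(Q,R)=\frac1{|Q|}\,\big|\{(x,y)\in Q^2:\ |x-y|\le R\}\big|$$
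be the mean number of particles within distance $R$ of a particle. For large pieces of a crystal, it is of order $R^3$.

\begin{theorem}\label{general}
Let $3<m<4$ and let $n>m$ be arbitrary. Then the conclusion of theorem \ref{main} holds, or else there are finite configurations $Q_i$ with
$$\frac{H(Q_i)}{|Q_i|}\to-B\qquad\text{and}\qquad\limsup_{i\to\infty}\mathcal N(Q_i,R)\le CR^{m-1}\quad\text{for all }R\ge1 .$$
\end{theorem}

\begin{proof}
If there is no dilute sequence, the previous proof applies. Otherwise take such a sequence. Since $u$ is decreasing, proposition \ref{IR} gives $u(R)\le\rho+CR^{m-4}$ for $R\ge2$. Hence
$$\sigma(|x|\le R)\le CR^{m-1}+C\rho R^3 .$$
For the $i$-th state, let $Q_i$ be the restriction to a large cube of a typical configuration of the underlying ergodic measure. The mean absolute interaction across the boundary of the cube is of smaller order than its volume. So the ergodic theorem lets us arrange that $H(Q_i)/|Q_i|$ is within $1/i$ of $e/\rho$, and that $\mathcal N(Q_i,R)$ is within $1/i$ of $\sigma(|x|\le R)$ for all integers $R\le i$. The result follows from $\rho\to0$ and proposition \ref{dilute}.
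\end{proof}

Since $m-1<3$, the second alternative describes nearly optimal clusters that are fractal. It is false if nearly optimal clusters have a local density bounded below at all scales, which is much less than the crystallization conjecture \cite{BL} predicts.

\begin{appendice}
We verify the numerical statements used in section 5.

(a) The series for $d(m,n)$ decreases with $n$, so take $n=17/4$. For $3\le m\le4$, the derivative in $m$ of the term $j=0$ is at most $-1/(9\times3.25)<-0.034$. The derivatives of the other terms add up to at most $\sum_{j\ge1}(2j+2)^{-3}<0.026$. So $d(m,n)\ge d(4,17/4)$. The first seven terms of this last series are at least
$$0.4102,\quad0.0507,\quad0.0157,\quad0.0068,\quad0.0035,\quad0.0021,\quad0.0013,$$
whose sum exceeds $0.49$.

(b) Let $f(r)=0.49\,r-0.17\,r^2-0.065\log r$. For $r\le1/4$,
$$f(r)\ge0.4475\,r-0.065\log r\ge0.065\Big(1+\log\frac{0.4475}{0.065}\Big)>0.19 .$$
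On $[1/4,1]$, the derivative $f'$ is concave and positive at both ends. So $f$ increases there.

(c) For $(n,m)=(17/4,4)$ we have $\Phi=16r^{-17/4}-17r^{-4}$, and
$$\frac12\int_{0.3}^\infty\Phi=\frac12\Big(\frac{16}{3.25}\,0.3^{-3.25}-\frac{17}3\,0.3^{-3}\Big)<18.3 .$$
Let $L_s$ be the sum of $|x|^{-s}$ over the nonzero points of the face centered cubic lattice with minimal distance $1$. Large pieces of this lattice, optimally dilated, give
$$B\ge\tfrac12\,L_4\,(L_4/L_{17/4})^{16}.$$
The classical values \cite{JI} satisfy $25.338<L_4<25.339$ and $L_5<16.968$. The shells $|x|^2=1,\dots,7$ contain $12,6,24,12,24,8,48$ points. They contribute more than $19.078$ to $L_4$, more than $15.865$ to $L_5$, and less than $18.062$ to $L_{17/4}$. H\"older's inequality on the remaining points gives
$$L_{17/4}\le18.062+6.261^{3/4}\times1.103^{1/4}<22.12 .$$
Therefore $B>\frac12\times25.338\times(25.338/22.12)^{16}>110$.
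\end{appendice}

\end{document}
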